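# The maximin share gap vanishes as the number of agents grows

Claude

*Autonomous unpublished manuscript*

## 1. The problem and the results

There are $n$ agents and finitely many indivisible items. For **goods**, agent $i$ has an additive valuation $v_i\ge 0$. For **chores**, she has an additive cost $c_i\ge0$, and every chore must be allocated. Her 1-out-of-$d$ share is

$$\mu_i^d=\max_{(P_1,\dots,P_d)}\min_j v_i(P_j)\quad\text{(goods)},\qquad \mu_i^d=\min_{(P_1,\dots,P_d)}\max_j c_i(P_j)\quad\text{(chores)},$$

where $(P_1,\dots,P_d)$ ranges over partitions of the items. Her *maximin share* (MMS) is $\mu_i^n$.

It is not always possible to give every agent her MMS. The *MMS gap* for $n$ agents is the worst-case relative loss that some agent must accept. Feige, Sapir and Tauber (WINE 2021) asked **whether the gap tends to zero as $n\to\infty$**. We prove that it does.

### Best previous results

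I cite from memory and could not search the literature.

* **Goods.** The guaranteed fraction of the MMS rose from $2/3$ (Kurokawa, Procaccia and Wang) to $3/4$ (Ghodsi et al.), $3/4+3/3836$ (Akrami and Garg), $10/13$ (Heidari, Kaviani, Seddighin and Shahrezaei), and $7/9$ (Huang and Zhou, 2025).
* **Chores.** The best factor I know is $13/11$ (Huang and Segal-Halevi). For neither goods nor chores do I know a previous worst-case guarantee tending to 1.
* **Lower bounds.** For goods, Feige, Sapir and Tauber proved gaps of $1/40$ for $n=3$ and $n^{-4}$ for $n\ge4$. I also recall a 2026 preprint, I believe by Ezra and Kessler, proving gaps of $\Omega(1/\log^2 n)$ for goods and chores.
* **Ordinal guarantees.** These originate with Budish (2011). The best I know are $d=4\lceil n/3\rceil$ for goods (Akrami, Garg, Sharma and Taki) and $d=\lfloor 9n/11\rfloor$ for chores (Huang and Segal-Halevi).

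### What is new

There are absolute constants $C,n_0$ such that the following hold for all $n\ge n_0$ and any number of items.

**Theorem 1.** Let $\varepsilon_n=C(\log\log n)^{3/2}/\sqrt{\log n}$. Every goods instance has an allocation with $v_i(A_i)\ge(1-\varepsilon_n)\mu_i^n$ for all $i$. Every chores instance has an allocation with $c_i(A_i)\le(1+\varepsilon_n)\mu_i^n$ for all $i$.

**Theorem 2.** Let $s=\lceil C\log^3n\rceil$. Every goods instance has an allocation with $v_i(A_i)\ge\mu_i^{n+s}$ for all $i$. Every chores instance has an allocation with $c_i(A_i)\le\mu_i^{n-s}$ for all $i$.

Theorem 1 settles the question above. Theorem 2 reduces the ordinal loss from linear to polylogarithmic.

### The idea taken from the source

Chapter 4 of Hsu's dissertation *Fair Division of Indivisible Items* treats exact MMS with at most $n+5$ items. It works with ordered instances and makes two moves: inconvenient agents **mimic** a reference agent, and bundles of an MMS partition are handed out by **Hall's theorem**. The latter move also appears in Kuhn's lone-divider method and in work of Hummel.

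We turn these moves into an asymptotic method. Among many agents, about $\sqrt n$ can mimic one reference agent $g$ at little loss. We exchange most of $g$'s bundles for other agents' bundles, keeping the essential item counts exactly feasible, and distribute the new bundles by Hall's theorem. The few unmatched agents choose among $g$'s remaining bundles, and the mimics take the rest.

## 2. Tools

Throughout, $n$ is sufficiently large and $[t]=\{1,\dots,t\}$. Unallocated goods may be handed out arbitrarily.

We may assume that all shares are positive. For goods, an agent with share zero can be replaced by a copy of an agent with positive share; if there is none, there is nothing to prove. For chores, an agent with share zero can take everything.

**Lemma 1 (ordering; Bouveret and Lemaître).** Sort each agent's item values separately, so that all agents rank the items alike. Any allocation of the sorted instance yields an allocation of the original instance that is at least as good for everyone.

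*Proof.* At step $j$, the owner of the $j$-th best sorted item takes her favourite remaining original item. It is at least as good as her $j$-th favourite. ∎

A *deadline* is a positive integer $f$. It is *served* by an item of index at most $f$.

**Lemma 2.** If a finite multiset of deadlines has at most $t$ members in $[t]$ for every $t$, then its members can be served by distinct items.

*Proof.* The $s$-th smallest deadline is at least $s$. Serve it with item $s$. ∎

**Lemma 3 (classical quota rounding).** Let $\omega_i\ge0$ sum to 1. There is a partition $(A_i)$ of $[m]$ such that, for every $i$, every $\varepsilon>0$ and every nonincreasing $u:[m]\to[0,\varepsilon]$,
$$|u(A_i)-\omega_i u([m])|\le\varepsilon .$$

*Proof.* Consider the constraints $x\ge0$, $\sum_i x_{ij}=1$, and $\lfloor\omega_it\rfloor\le\sum_{j\le t}x_{ij}\le\lceil\omega_it\rceil$. They come from two laminar families, so their matrix is totally unimodular. Since $x_{ij}=\omega_i$ is feasible, there is an integral solution. Finally, $u$ is a nonnegative combination of prefix indicators with total coefficient at most $\varepsilon$. ∎

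The next lemma is iterated rounding in the style of Beck–Fiala and Karmarkar–Karp. Eisenbrand, Pálvölgyi and Rothvoß used such monotone systems for bin packing. A *chain* is a set of linear forms, with coefficients in $[0,1]$, that is totally ordered coefficientwise.

**Lemma 4.** Each agent has a probability distribution on her own options. Let $x$ be the vector of all positive probabilities, and suppose it has at most $M$ coordinates. Given at most $H$ chains, one can choose one option of positive probability per agent so that the resulting $0/1$ vector $y$ satisfies
$$|a(y)-a(x)|\le 8H(\lceil\log_{4/3}M\rceil+1)$$
for every form $a$ in the chains.

*Proof.* Suppose $f$ coordinates are currently fractional, and freeze the others. If $f\le8H$, finish arbitrarily. This changes each form by at most $8H$.

Otherwise, restrict the forms to the fractional coordinates. Within each chain, group them by $\lfloor\|a\|_1/(8H)\rfloor$ and choose one representative per group. There are at most $f/8+H\le f/4$ representatives. At most $f/2$ agents have fractional coordinates.

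Move to a vertex of the polytope of nonnegative vectors that preserve these agents' sums and the representatives' values. At most $3f/4$ coordinates remain fractional. Each restricted form is comparable with its representative, so their $\ell_1$-distance is less than $8H$. Its value therefore changes by at most $8H$. There are at most $\lceil\log_{4/3}M\rceil$ such rounds. ∎

The last tool is a form of the proximity argument of Cook, Gerards, Schrijver and Tardos.

**Lemma 5.** Let $w_1,\dots,w_E\in\mathbb Z^\rho$ have $\ell_1$-norm at most $\kappa$, where $\kappa\ge1$. Suppose $0\le u\le x$ in $\mathbb R^E$ and $\sum_e x_ew_e=0$. Then there is an integer vector $0\le y\le u$ with $\sum_e y_ew_e=0$ and
$$\|x-y\|_1\le(\rho+1)\kappa^\rho\,(E+\|x-u\|_1).$$

*Proof.* Each extreme ray of the cone $\{z\ge0:\sum z_ew_e=0\}$ has support of size at most $\rho+1$. By Cramer's rule and Hadamard's inequality, it has an integer generator of $\ell_1$-norm at most $(\rho+1)\kappa^\rho$. By Carathéodory's theorem, $x$ is a nonnegative combination of at most $E$ such generators.

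For each coordinate $e$ in turn, decrease the coefficients of generators that are positive at $e$ until that coordinate is at most $u_e$. Positive entries are at least 1, so this decreases the coefficients by at most $x_e-u_e$ in total. Then round all coefficients down. The overall decrease in coefficients is at most $\|x-u\|_1+E$. ∎

## 3. A small surplus suffices: proof of Theorem 2

Put $h=\lfloor\log_2(8n^2)\rfloor+1$. Let $L=O(\log^2n)$ be the bound of Lemma 4 for $H=h+1$ and $M=3n^2$. Put $r=(2h+1)L=O(\log^3n)$.

For a set $B$ of indices, let $e_s(B)$ be its $2^s$-th smallest element, or $\infty$ if $|B|<2^s$.

The following statement implies Theorem 2 for goods, after scaling each share to 1. We use it again in Section 5.

**Proposition 6.** Suppose each agent $i$ has $d_i\in[n,2n]$ disjoint bundles of goods, each worth at least 1 to her. If $\frac1n\sum_i(d_i-n)\ge10(r+2)$, then some allocation gives everyone value at least 1.

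*Proof.* **Step 1: reduce to at most $8n^2$ goods.** Order the goods by nonincreasing value, and put $T=4n^2$. If there are more than $2T$ goods, call those after $T$ the *tail*, and merge the tail into $T$ goods according to residues modulo $T$. We show that each agent loses at most two bundles.

Fix an agent, and extend her $d$ bundles to a partition. Let $S$ be her value for the tail and $w$ her value for good $T$. Each merged good is worth at most $w+S/T$: its first member is worth at most $w$, and each later member is worth at most the average of the preceding block of $T$ tail goods.

Sacrifice two bundles, including one with at least $T/d\ge d$ goods of $[T]$ and one with tail value at least $S/d$. Consider any other bundle $B$, with tail value $S_B$. Replace its tail by one sacrificed good of $[T]$, together with merged goods added until their value reaches $S_B-w$. The bundle loses no value and consumes merged value at most $S_B+S/T$. The supply suffices, because these allowances total at most $S-S/d+dS/T\le S$.

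Now cap all item values at 1 and order again. There are $m\le8n^2$ goods, and agent $i$ has $d_i-2$ disjoint bundles of value at least 1.

**Step 2: bundles that everyone accepts.** Put $\beta=\lfloor n/2\rfloor$. For $a\in[r]$, let $W_a=\{a,a+\beta,a+2\beta,\dots\}\cap[m]$. For every agent,
$$\beta\, v_i(W_a)\ge v_i(\{a,\dots,m\})\ge n-2-r\ge\beta ,$$
so $v_i(W_a)\ge1$. Also, for $t\ge r$,
$$\sum_a|W_a\cap[t]|\le r+(t-r)r/\beta. \tag{1}$$

**Step 3: a fractional choice.** Each agent discards her bundles that meet $[r]$ and takes the uniform distribution on the rest. Let $F(t)$ be the expected value of $\sum_i|B_i\cap[t]|$. Then $F(t)=0$ for $t\le r$. Since
$$\frac1{d_i-r-2}\le\frac1n-\frac{d_i-n}{2n^2}+\frac{2(r+2)}{n^2},$$
the hypothesis gives, for $t\ge r$,
$$F(t)\le(t-r)\Bigl(1-\frac{3(r+2)}n\Bigr)\le(t-r)(1-r/\beta). \tag{2}$$

**Step 4: rounding.** Give each agent an additional, empty, dummy option. For $s=0,\dots,h-1$ in turn, remove total probability $2L$ from the options with finite $e_s$, in increasing order of $e_s$. If less is available, remove all of it. Move removed probability to the respective agents' dummy options.

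For each $t$, let $M(t)$ be the maximum of $|B\cap[t]|$ over surviving options. If $M(t)>0$, put $s(t)=\lfloor\log_2M(t)\rfloor$. Some surviving option has $e_{s(t)}\le t$. Hence stage $s(t)$ removed the full $2L$, all from options with at least $2^{s(t)}$ elements in $[t]$. The expected load on $[t]$ is now at most $F(t)-2^{s(t)+1}L$.

The forms with coefficients $|B\cap[t]|/2^{s(t)+1}$ fall into $h$ chains according to $s(t)$. The indicator of the dummy options is one more chain. Lemma 4 gives choices $B_i$ with
$$\sum_i|B_i\cap[t]|\le F(t)\quad\text{for all }t,$$
and with at most $2Lh+L=r$ dummy choices. (If $M(t)=0$, the load is zero.)

Assign distinct sets $W_a$ to the agents with dummy choices. Regard every element of every assigned set as a deadline. By (1), (2) and Lemma 2, all deadlines can be served. Each agent receives goods at least as valuable as her assigned set. ∎

**Proof of Theorem 2 for chores.** Put $d=n-2Lh-1$, and scale so that $\mu_i^d=1$. Order the chores by nonincreasing cost.

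Merge the chores after position $n^2$ according to residues modulo $n^2$. Comparing each chore with the preceding block shows that a merged chore costs at most $d/n^2\le1/n$.

Each agent can now partition the chores into $d+1$ bundles of cost at most 1. To do so, she removes the chores after position $n^2$ from her $d$ bundles and refills the bundles in turn with merged chores. When a chore does not fit, she puts it in an extra bundle and moves to the next bundle. Everything is placed, since the total cost is at most $d$. The extra bundle costs at most $d/n$. Order the instance again.

For $s=0,\dots,h-1$, select the $2L$ not yet selected agents for whom the minimum of $e_s$ over their bundles is smallest. Assign each a bundle attaining her minimum.

The other $d+1$ agents take uniform distributions on their $d+1$ bundles. Their expected load on $[t]$ is exactly $t$. Define $s(t)$ from their options as above. Lemma 4 gives them bundles with total load at least $t-2^{s(t)+1}L$. Each of the $2L$ agents selected at stage $s(t)$ adds at least $2^{s(t)}$.

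Thus, for every chore $t$, the $t$-th smallest element of the multiset union of the assigned bundles is at most $t$. Give chore $t$ to the holder of that element. Every agent pays at most the cost of her assigned bundle. Since $\mu_i^d$ is nonincreasing in $d$, the theorem follows. ∎

## 4. The mimicking proposition

Put $\lambda=\log\log n$. For a small absolute constant $\eta\in(0,1)$, fixed below, let
$$k=4\bigl\lfloor\eta\sqrt{\log n}/\lambda^{3/2}\bigr\rfloor,\qquad \varepsilon=1/k,\qquad K=\lceil10k\ln k\rceil .$$
Note that $\varepsilon^4(1+\varepsilon)^{K-1}>1$.

A *system* consists of the following data for each agent $i$:

* *thresholds* $t_{i,1},\dots,t_{i,K}\in\{0,\dots,kn\}$, whose maximum is denoted $t_i$;
* a partition of $[t_i]$ into $n$ labelled, possibly empty, sets called her *cores*;
* an integer *tag* $z(B)\ge0$ for each core $B$, with $|B|+z(B)\le k^3$.

Every agent's tags must sum to the same number $Z$. At most $n\log^4n$ cores in total may be *marked*.

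**Proposition 7.** For every system there are a nonempty set $G$ of agents and an integer $0\le b\le\min_{i\in G}t_i$ with the following property. Choose any $g\in G$. For each $i\notin G$, choose any family $\mathcal F_i$ of at least $\varepsilon^2n$ cores of $g$. Then each agent $i$ can be assigned a core $B_i$ and deadlines $f_i(j)$, for $j\in B_i$, such that:

**(a)** Each agent is of one of three kinds.

* An *owner* gets an unmarked core of her own, and $j\le t_{i,\ell}$ implies $f_i(j)\le t_{i,\ell}$.
* The *mimics* are the agents of $G$. They get distinct cores of $g$, and $j\le t_{g,\ell}$ implies $f_i(j)\le t_{i,\ell}$.
* A *leftover agent* gets a core in $\mathcal F_i$, and $f_i(j)=j$. There are at most $n^{1/4}$ such agents.

**(b)** For $t\le b$, at most $t$ deadlines lie in $[t]$. For $y\ge1$, at most $3\varepsilon y$ deadlines lie in $(b,b+y]$.

**(c)** $\sum_i z(B_i)=Z$. If all $t_i$ are equal, then $b$ is their common value and $\sum_i|B_i|=b$.

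*Proof.* Define
$$V=6K(2+\lceil2\log_2n\rceil),\qquad D=(k^3+1)\bigl(V(k^3+1)\bigr)^{7K},$$
$$r_0=(7K+1)(k^3+1)^{7K}(2D+6K+\log^4n).$$
Let $\Lambda$ be the least power of two that is at least $4k^4r_0$. The logarithms of $D$, $r_0$ and $\Lambda$ are $O(K\lambda)=O(k\lambda^2)$, with constants independent of $\eta$. In particular, all three numbers are $n^{o(1)}$.

**Step 1: find the mimics.** Let $\tau$ be the $\lceil\varepsilon n\rceil$-th largest $t_i$. Sort all thresholds that are at most $\tau$, with multiplicity. Let $Y_0$ consist of $0$, $\tau$, and every $\lceil n/4\rceil$-th entry of this list. Then $|Y_0|\le4K+2$, and:

> $(*)$ At most $n/4$ agents have a threshold strictly between two given consecutive points of $Y_0$. Fewer than $\varepsilon n$ agents have a threshold above $\tau$.

For each agent $i$, enlarge $Y_0$ to a set $Y_i$ as follows. Scan her thresholds in increasing order. Add a threshold if it lies less than $\Lambda$ beyond the preceding point of the current set.

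Then $|Y_i|\le6K$. Each threshold of $i$ either belongs to $Y_i$ or lies at least $\Lambda$ beyond the preceding point of $Y_i$. Each added point lies within $K\Lambda$ to the right of a point of $Y_0$.

Define $\pi_i(t)=t$ for $t\in Y_i$. For any other positive integer $t$, let $t^-$ be the preceding point of $Y_i$, and put
$$\pi_i(t)=t^-+2^{\lfloor\log_2(t-t^-)\rfloor}.$$
The map $\pi_i$ is nondecreasing, satisfies $\pi_i(t)\le t$, and takes at most $V$ values on $\{0,\dots,kn\}$.

The *signature* of $i$ is $\bigl(Y_i,\pi_i(t_{i,1}),\dots,\pi_i(t_{i,K})\bigr)$. The number of signatures is at most
$$(6K^2\Lambda+1)^KV^K=\exp\bigl(O(k^2\lambda^3)\bigr)=\exp\bigl(O(\eta^2\log n)\bigr).$$
Fix $\eta$ so that this is at most $n^{1/4}$. At least $\varepsilon n$ agents have $t_i\ge\tau$. Among them, choose a set $G$ of exactly $\lceil\sqrt n\rceil$ agents with the same signature. Put $\gamma=|G|/n$.

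Write their common set $Y_i$ as $0=b_0<\dots<b_R$ and their common map as $\pi$. Put $b=b_R$. Then $\tau\le b\le t_i$ for all $i\in G$. With $b_{R+1}=\infty$, call $I_a=(b_{a-1},b_a]$, for $1\le a\le R+1$, the *cells*.

Now let $g$ and the families $\mathcal F_i$ be given.

**Step 2: standard deadlines.** Take any agent $i$ and a position $j\le t_i$ in a cell $I_a$. Let $t$ be her smallest threshold with $t\ge j$, and put
$$\delta_i(j)=\min\{b_a,\pi(t)\}.$$
These deadlines have three properties.

* **(D1)** $\delta_i(j)$ lies in the same cell as $j$.
* **(D2)** If $j\le t_{i,\ell}$, then $\delta_i(j)\le\pi(t_{i,\ell})$.
* **(D3)** Let $J$ consist of the first $y$ positions of $I_a$, where $1\le y<|I_a|$. At most $2y$ positions $j$ have $\delta_i(j)\in J$. There are none unless $i$ has a threshold strictly between $b_{a-1}$ and $b_a$. There are also none if $i=g$ and $y<\Lambda$.

The first two follow directly from the definition and the monotonicity of $\pi$. For (D3), $\delta_i(j)\in J$ forces $b_{a-1}<j\le t<b_a$ and $t-b_{a-1}<2y$. If $i=g$, then also $t-b_{a-1}\ge\Lambda$. Since $\Lambda$ is a power of two, this gives $\pi(t)-b_{a-1}\ge\Lambda$.

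The *type* of a core $B$ of agent $i$ consists of its tag and the multiset $\{\delta_i(j):j\in B\}$. Each agent uses at most $7K$ distinct deadlines, drawn from a common set of at most $V$ values. Hence there are at most $D$ types. By (D1), the type $\phi$ determines the *profile*
$$w_\phi=\bigl(1,\ z(B),\ |B\cap I_1|,\dots,|B\cap I_R|\bigr).$$
This vector has at most $7K$ coordinates and $\ell_1$-norm at most $k^3+1$.

**Step 3: an integral exchange.** Let $n_\phi$ be the number of $g$'s cores of type $\phi$. Since $b\le t_g$,
$$\sum_\phi n_\phi w_\phi=(n,Z,|I_1|,\dots,|I_R|). \tag{3}$$
For any other agent, the sum of her profiles agrees with (3) in the first two coordinates and is no larger in the rest.

Let $p_\phi$ be $1/n$ times the number of cores of type $\phi$ belonging to agents outside $G$. Define $p^\circ_\phi$ in the same way, counting only unmarked cores. Put $q_\phi=(1-\gamma)n_\phi$. If $\mathbf e_a$ is the unit vector for cell $I_a$, there are slacks $s_a\ge0$ with
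$$\sum_\phi p_\phi w_\phi+\sum_{a\le R}s_a\mathbf e_a-\sum_\phi q_\phi w_\phi=0. \tag{4}$$
Moreover, $\|p-p^\circ\|_1\le\log^4n$.

Apply Lemma 5 with $x=(p,s,q)$ and $u=(p^\circ,s,q)$. We obtain nonnegative integer vectors $p'\le p^\circ$, $s'\le s$ and $q'\le q$ that satisfy (4), with
$$\nu:=\sum_\phi(q_\phi-q'_\phi)\le r_0 .$$
The first coordinate of (4) gives $\sum p'_\phi=\sum q'_\phi=n-|G|-\nu$.

**Step 4: assign the cores.** Create $p'_\phi$ slots of type $\phi$. Join a slot to every agent outside $G$ who has an unmarked core of that type.

For any set $\Phi$ of types, an agent contributes at most 1 to $\sum_{\phi\in\Phi}p^\circ_\phi$. She contributes only if she has an unmarked core with type in $\Phi$. Since $p'\le p^\circ$, Hall's condition holds, and all slots can be matched to distinct agents.

The matched agents are the owners. Each takes an unmarked core of her own of the matched type, with her standard deadlines. The other $\nu\le n^{1/4}$ agents outside $G$ are the leftover agents.

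Form a reserve containing, for each type $\phi$,
$$n_\phi-q'_\phi=\gamma n_\phi+(q_\phi-q'_\phi) \tag{5}$$
of $g$'s cores of that type. The reserve has $|G|+\nu$ cores.

Call a core of $g$ *unsuitable* if its type has $\gamma n_\phi<r_0$, or if it meets the first $\Lambda$ positions of some cell. The number of unsuitable cores is at most
$$Dr_0/\gamma+6K\Lambda=n^{1/2+o(1)}<\varepsilon^2n.$$
Each leftover agent $i$ can therefore take a suitable core of $\mathcal F_i$, with deadlines $f_i(j)=j$. These choices need not be distinct, since a core only specifies deadlines. For each choice, delete one core of the same type from the reserve. By (5), the reserve initially has at least $r_0\ge\nu$ cores of that type, so this is possible.

Give the remaining $|G|$ reserve cores to the agents of $G$, with deadlines $\delta_g$. If $i\in G$ and $j\le t_{g,\ell}$, then
$$\delta_g(j)\le\pi(t_{g,\ell})=\pi(t_{i,\ell})\le t_{i,\ell}.$$
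Together with (D2) for the owners, this proves (a).

**Step 5: count the deadlines.** Exactly $p'_\phi+n_\phi-q'_\phi$ assigned cores have type $\phi$. By (3) and (4), their profiles sum to
$$(n,\ Z,\ |I_1|-s'_1,\dots,|I_R|-s'_R).$$
If all $t_i$ are equal, then $b=\tau=t_i$ and $s=s'=0$. This proves (c). Every deadline lies in the same cell as its position, so each bounded cell $I_a$ contains at most $|I_a|$ deadlines.

Now let $J$ be the first $y$ positions of a cell $I_a$, with $1\le y<|I_a|$.

Since $p'\le p$, property (D3) bounds the number of owners' deadlines in $J$ by
$$\frac{2y}{n}\cdot\#\{i:\ i\text{ has a threshold strictly between }b_{a-1}\text{ and }b_a\}.$$
By $(*)$, this is at most $y/2$ in every cell, and at most $2\varepsilon y$ in the last cell.

Mimics and leftover agents have no deadlines in $J$ if $y<\Lambda$. If $y\ge\Lambda$, the mimics have at most $2\gamma y+k^3\nu$, by (5) and (D3). The leftover agents have at most $k^3\nu$. These two bounds total at most $\varepsilon y$, because $2\gamma\le\varepsilon/2$ and $\Lambda\ge4k^4r_0$.

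Thus $J$ contains at most $y$ deadlines, and at most $3\varepsilon y$ if it lies in the last cell. Adding the bounds for the preceding full cells proves (b). ∎

## 5. Proof of Theorem 1 for goods

For each agent, fix an MMS partition and divide each good's value by the value of its bundle. The new valuation is at most $v_i/\mu_i^n$. Then order the goods $1,\dots,m$ by nonincreasing value.

Each agent now has a partition into $n$ bundles of value exactly 1. It suffices to give everyone value at least $1-5\varepsilon$.

A good is *large* for an agent if it is worth at least $\varepsilon$ to her, and *small* otherwise. Mark each bundle of her partition whose small goods have total value at least $\varepsilon$. Let $m_i$ be her number of marked bundles.

### Case 1: $\sum_i m_i>n\log^4n$

From each marked bundle, remove small goods of total value in $[\varepsilon,2\varepsilon)$. Any $k$ of an agent's removed pieces form a bundle of value at least 1. Hence agent $i$ has $n+\lfloor m_i/k\rfloor\le2n$ disjoint bundles worth at least $1-2\varepsilon$.

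The average surplus is at least $(\log^4n)/k-1$. Since $k\le\sqrt{\log n}$, this exceeds the $O(\log^3 n)$ required by Proposition 6. After rescaling, that proposition gives everyone at least $1-2\varepsilon$.

### Case 2: $\sum_i m_i\le n\log^4n$

**The system.** Put $\theta_\ell=\varepsilon(1+\varepsilon)^{\ell-1}$ and $t_{i,\ell}=\#\{j:v_i(j)\ge\theta_\ell\}$. Then $[t_i]$ is the set of $i$'s large goods, and $t_i\le kn$.

Her cores are the large parts of her bundles. They inherit the marks, have at most $k$ goods each, and get tag zero. Take $G$ and $b$ from Proposition 7.

Call $Q=\{b+1,\dots,m\}$ the *pool*, and put $u_i(j)=\min\{v_i(j),\varepsilon\}$ for $j\in Q$. Choose $g\in G$ minimizing $u_g(Q)$, and write $U=u_g(Q)$.

For $i\notin G$, let $\mathcal F_i$ consist of the cores $B$ of $g$ with
$$v_i(B)\ge v_i([t_g])/n-\varepsilon .$$
To agent $i$, the cores of $g$ have mean value $v_i([t_g])/n$ and values in $[0,k]$. So at least a fraction $\varepsilon/k=\varepsilon^2$ of them belong to $\mathcal F_i$. Proposition 7 now supplies cores and deadlines, and by (a) all deadlines are at most $m$.

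**Serving the deadlines.** Give each leftover agent the additional deadlines $b+\lceil\varepsilon n\rceil+sn$, for $s=0,1,\dots$, as long as they are at most $m$. None of these lies in $(b,b+y]$ if $y<\varepsilon n$. Otherwise, their number in that interval is at most $n^{1/4}(1+y/n)\le\varepsilon y$.

Serve the deadlines in $[b]$ by Lemma 2. At most $4\varepsilon y$ of the others lie in $(b,b+y]$, so the $s$-th smallest of them is at least $b+sk/4$. Serve it with good $b+sk/4$.

This uses only every $(k/4)$-th good of the pool. Since $u_i$ is nonincreasing, the unused part $Q'$ of the pool satisfies
$$u_i(Q')\ge(1-4\varepsilon)u_i(Q)\ge(1-4\varepsilon)U\qquad(i\in G). \tag{6}$$

**Leftover agents.** The goods serving the core deadlines are worth at least $v_i([b])/n-\varepsilon$, since $b\le t_g$. By monotonicity, the goods serving the additional deadlines are worth at least $(v_i(Q)-\varepsilon n)/n$. The total is at least $1-2\varepsilon$.

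**Owners.** For $j\in B_i$, choose $\ell$ with $\theta_\ell\le v_i(j)<(1+\varepsilon)\theta_\ell$. By (a), the good serving $f_i(j)$ has index at most $t_{i,\ell}$. It is therefore worth at least $\theta_\ell\ge(1-\varepsilon)v_i(j)$. The core is unmarked, so the agent receives at least $(1-\varepsilon)^2$.

**Mimics.** For $i\in G$, put $\sigma_i=1-v_g(B_i)$. The same argument, with $\ell$ chosen from $v_g(j)$, shows that $i$ already has value at least $(1-\varepsilon)(1-\sigma_i)$.

The mimics hold distinct cores, and all of $g$'s small goods lie in $Q$. Hence $\sum_{i\in G}\sigma_i\le U$. If $U=0$, we are done.

Otherwise, split $Q'$ by Lemma 3 with weights $\sigma_i/U$, giving any remaining weight to a dummy recipient. By (6), agent $i$ gains at least $(1-4\varepsilon)\sigma_i-\varepsilon$. Her total is at least
$$(1-\varepsilon)(1-\sigma_i)+(1-4\varepsilon)\sigma_i-\varepsilon\ge1-5\varepsilon. \qquad ∎$$

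## 6. Proof of Theorem 1 for chores

Scale each MMS to 1 and order the instance. Add zero-cost chores, if necessary, so that there are at least $kn$ chores. Every chore costs at most 1, and each agent's total cost is at most $n$.

Call the $kn$ costliest chores the *head*, and number them $1,\dots,kn$ in **nondecreasing** order of cost. The others form the *tail* $T$. A chore is *small* for an agent if it costs her at most $\varepsilon$. Every tail chore is small for everyone.

**The system.** Fix an agent $i$ and her MMS partition. Let $\sigma_P$ be the cost of the small chores in its bundle $P$, and put
$$S=\sum_P\sigma_P,\qquad \omega_P=\frac{\sigma_P+\varepsilon}{S+\varepsilon n}.$$
These weights sum to 1 and satisfy $\omega_P\le(k+1)/n$ and $\omega_PS\le\sigma_P+\varepsilon$.

Redistribute her small head chores by Lemma 3 with these weights, listing them by nonincreasing cost. The core $B$ corresponding to $P$ consists of the non-small chores of $P$ and its share of the small head chores. Obtain the tags by rounding the numbers $\omega_Pkn$ up or down, preserving their sum $Z=kn$.

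Lemma 3, applied also to a constant function, gives
$$|B|+z(B)\le k+2\bigl(k(k+1)+1\bigr)\le k^3 .$$
It also gives
$$c_i(B)+\frac{z(B)}{kn}c_i(T)\le(1-\sigma_P)+\omega_PS+\varepsilon+\frac{c_i(T)}{kn}\le1+3\varepsilon. \tag{7}$$

Put $\theta_\ell=\varepsilon^4(1+\varepsilon)^{\ell-1}$ and $t_{i,\ell}=\#\{j\in[kn]:c_i(j)\le\theta_\ell\}$. Every $t_i$ equals $kn$. Mark no cores, and apply Proposition 7.

Choose $g\in G$ maximizing $c_g(T)$. For $i\notin G$, let $\mathcal F_i$ consist of the cores $B$ of $g$ with
$$c_i(B)+\frac{z(B)}{kn}c_i(T)\le1+\varepsilon .$$
The left side sums to at most $n$ over $g$'s cores. Hence $|\mathcal F_i|\ge\varepsilon n/(1+\varepsilon)\ge\varepsilon^2n$.

**The allocation.** By (a) and (c), $b=kn$ and there are exactly $kn$ deadlines, all in $[kn]$. By (b) and Lemma 2, serving them allocates the whole head.

By (c), the weights $z(B_i)/(kn)$ sum to 1. Split the tail by Lemma 3 with these weights. Agent $i$ pays at most $z(B_i)c_i(T)/(kn)+\varepsilon$ for her tail chores.

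A leftover agent therefore pays at most $1+2\varepsilon$ in total.

For an owner put $o=i$, and for a mimic put $o=g$. For $j\in B_i$, take the least $\ell$ with $c_o(j)\le\theta_\ell$. By (a), the chore serving $f_i(j)$ costs agent $i$ at most
$$\theta_\ell\le(1+\varepsilon)c_o(j)+\varepsilon^4 .$$
Since $|B_i|\le k^3$, her head chores cost at most $(1+\varepsilon)c_o(B_i)+\varepsilon$. Also, $c_i(T)\le c_o(T)$. By (7) for agent $o$, her total cost is at most
$$(1+\varepsilon)(1+3\varepsilon)+2\varepsilon\le1+7\varepsilon .$$

As $\varepsilon=O\bigl((\log\log n)^{3/2}/\sqrt{\log n}\bigr)$, this completes the proof of Theorem 1. ∎

## 7. Scope

For every fixed $\alpha<1$, an $\alpha$-MMS allocation of goods can fail to exist only for boundedly many agents. The same holds for chores and every fixed $\alpha>1$. If the $\Omega(1/\log^2n)$ lower bound is as I recall it, the gap is $(\log n)^{-\Theta(1)}$ in both settings. No proof above uses that bound.

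The results are asymptotic, and $n_0$ is large. They do not improve the guarantees for small $n$, determine the exact exponent of $\log n$, or decide whether $\mu_i^{n+1}$ can always be guaranteed for goods.
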